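\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\Bb}{\overline B}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{par}
\DeclareMathOperator{\Frac}{Frac}

\title{The relations in the $E_2$ page of the May spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
May proposed generators for the $E_2$ page of his spectral sequence at the prime $2$ in 1964. The relations among them have been known only in a range. We give a presentation of this algebra valid in all degrees. The generators are the entries of a square-zero matrix and the coordinates of certain vectors in an exterior algebra, and the remaining relations form three families, each quadratic in these vectors. The main tool is a Cartan--Eilenberg type spectral sequence for a non-normal quotient of the Hopf algebra $\F_2[GL_e]$. It yields an additive basis and shows that the cohomology of the associated graded algebra of each $\mathcal A(n)$ is Cohen--Macaulay. We use this to prove that the list of relations is complete.
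\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal A$ be the mod $2$ Steenrod algebra. The usual first step toward its cohomology is the May spectral sequence
\[ E_2=H^*(E^0\mathcal A)\implies H^*(\mathcal A). \]
May \cite{may-thesis,may} identified the $E_2$ page with the cohomology of a small complex. Put
\[ X_n=\F_2[R_{ac}:1\le a<c\le n],\qquad dR_{ac}=\sum_{a<i<c}R_{ai}R_{ic}, \]
where $R_{ac}$ has degree $1$ and corresponds to $\xi_{c-a}^{2^{a-1}}$. Set $R_{ac}=0$ for $a\ge c$. The cohomology $H_n$ of $X_n$ is that of $E^0\mathcal A(n-2)$, and $E_2=\operatorname{colim}_nH_n$.

There are two kinds of evident classes. The first are the squares $b_{ac}=R_{ac}^2$. For the second, split an interval $(p,q]=\{p+1,\dots,q\}$ into two nonempty sets $S,T$ of the same size, and put
\[ h_{S,T}=\det(R_{st})_{s\in S,\,t\in T}. \]
May conjectured that these classes generate. Tangora \cite{tangora} recorded the relations needed in low stems. Lin \cite{lin}, whose determinantal notation we follow, conjectured a complete list of relations \cite[Conjecture 2.21]{lin} and verified it by computer for the algebra called $H_8$ here. Together with the class $h_7$, that algebra accounts for the stems up to $285$. In this paper we determine all the relations, for every $n$.

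Let $V$ have basis $e_1,\dots,e_n$, and write $e_J=\bigwedge_{j\in J}e_j$. Regard $b=(b_{ac})$ as the strictly upper triangular operator $be_c=\sum_ab_{ac}e_a$. For $0\le p\le q\le n$ collect the classes $h_{S,T}$ into a vector
\[ \eta_{p,q}=\sum_{S\sqcup T=(p,q]}h_{S,T}\,e_{(0,p]\cup S} \]
of exterior degree $(p+q)/2$. Our conventions are that $\eta_{p,p}=e_{(0,p]}$ and that $\eta_{p,q}=0$ when $q-p$ is odd. For an operator $f$ on $V$, define an operator on $\Lambda V\ot\Lambda V$ by
\[ \Omega_f^k(e_J\ot y)=\sum_{I\subset J,\ |I|=k}e_{J\setminus I}\ot\Big(\bigwedge_{i\in I}fe_i\Big)\wedge y. \]
Thus $\Omega_f^k$ moves $k$ indices from the first factor to the second by way of $f$.

\begin{theorem}\label{thm:main}
The commutative $\F_2$-algebra $H_n$ is presented by the generators $b_{ac}$ and $h_{S,T}$, the matrix equation $b^2=0$, and the coefficients of the following identities, for all $0\le p\le q\le r\le s\le n$:
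\begin{align}
\Omega_b^k(\eta_{r,s}\ot\eta_{p,q})&=\begin{cases}\eta_{q,s}\ot\eta_{p,r}&2k=r-q,\\0&2k>r-q,\end{cases}\tag{R1}\\
\Omega_1^k(\eta_{p,s}\ot\eta_{q,r})&=\begin{cases}\eta_{p,r}\ot\eta_{q,s}&2k=s-r,\\0&2k>s-r,\end{cases}\tag{R2}\\
\eta_{p,r}\ot\eta_{q,s}&=0\qquad\text{if $r-q$ is odd}.\tag{R3}
\end{align}
With no bound on the indices, this is a presentation of the May $E_2$ page.
\end{theorem}

Several of these relations have counterparts in Lin's list, notably $b^2=0$ and the formulas for products over overlapping intervals. The two lists are organized differently, and we have not compared them term by term. By the theorem, any list of valid relations is complete exactly when it implies ours. We do not claim that ours is minimal.

Our first step resembles Belmont's treatment \cite{belmont} of the Cartan--Eilenberg spectral sequence for a quotient of Hopf algebras $\Gamma\to\Sigma$ that is not conormal, which builds on Davis and Mahowald \cite{dm} and on work of Bruner and Rognes. In that setting $\Phi=\Gamma\,\square_\Sigma\,\F_2$ is only a comodule algebra. One can nevertheless build comodules out of $\Phi$ and compute the pieces over $\Sigma$ by change of rings. We work with the quotient $\F_2[GL_e]\to\F_2[U]$, where $U$ is the unitriangular group. We use a filtration by pieces of $\Phi$ where Belmont uses a resolution, so our spectral sequence is an analogue of hers and not a special case. It collapses, with the following result.

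Call a pair of partitions $(\kappa,\kappa')$ \emph{admissible} if
\[ t_r(\kappa,\kappa')=\min(\kappa_r,\kappa'_r)-\max(\kappa_{r+1},\kappa'_{r+1}) \]
is even and nonnegative for all $r\ge1$. A \emph{pattern} is a sequence of partitions $\emptyset=\kappa^0,\kappa^1,\dots,\kappa^n=\emptyset$ in which consecutive pairs are admissible.

\begin{theorem}\label{thm:basis}
The algebra $H_n$ has a basis indexed by patterns, where a pattern has degree $\sum_{j,r}\max(\kappa^j_r-\kappa^{j-1}_r,0)$. It is reduced and Cohen--Macaulay of dimension $\lfloor n^2/4\rfloor$.
\end{theorem}

Generation and reducedness (the latter is \cite[Conjecture 2.27]{lin}) enter as steps in the proof, and we give full arguments for them. The object of the paper is the completeness of the relations. To prove it, we use the presented algebra to construct a rational function $\Theta$ on $\operatorname{Spec}H_m$, for a much larger $m$. Relations (R1) and (R2) say that $\Theta$ extends across codimension one. Since $H_m$ is Cohen--Macaulay, $\Theta$ extends everywhere, and a count of equivariant functions bounds the presented algebra from above. The plan of this argument is borrowed from the presentation of Demazure modules by generators and relations \cite{polo}. The passage from $n$ to $m$ is modelled on skew Howe duality.

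\subsection*{Outline}
Section \ref{sec:app} translates the relations into familiar terms. In Section \ref{sec:cess} we construct the spectral sequence and prove Theorem \ref{thm:basis}. Section \ref{sec:borel} counts equivariant functions, and Section \ref{sec:compare} proves Theorem \ref{thm:main}. The facts we need about square-zero matrices are collected in the appendix.

\section{Application: Relations among May's generators}\label{sec:app}

Let $A_n$ be the algebra defined by the presentation in Theorem \ref{thm:main}.

Taking $q=r$ in (R2) shows that $h_{S,T}=0$ if $S$ contains more than half of some final segment of $S\cup T$. It also shows that $h_{S,T}$ factors if $S$ contains exactly half of a proper final segment. The remaining $h_{S,T}$ are May's classes $h_i(S)$. For example,
\[ h_i=R_{i+1,i+2},\quad h_0(1)=h_{12,34},\quad h_0(1,2)=h_{123,456},\quad h_0(1,3)=h_{124,356}. \]
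Taking $p=q$ and $r=s$ in (R1) gives $h_{S,T}^2=\det(b_{st})_{s\in S,t\in T}$.

Here are some of the classical relations, in our indexing of the $b_{ac}$. Relation (R3) gives $h_ih_{i+1}=0$. Relation (R1) for $(p,q,r,s)=(0,0,2,4)$ and $(0,2,4,4)$ gives
\[ h_0h_0(1)=b_{13}h_2,\qquad h_2h_0(1)=b_{24}h_0. \]
Relation (R2) for $(0,1,5,6)$ and $k=1$ gives $h_1(1)h_0(1,3)=h_1h_3h_0(1,2)$.

Three general consequences will be used later. Let $\iota_c$ be contraction with the covector $e_c^*\circ b$, and put $\iota_I=\prod_{c\in I}\iota_c$. Expanding minors gives
\begin{equation}\label{eq:dual}
\Omega_b^k(y\ot y')=\sum_{|I|=k}\iota_Iy\ot(e_I\wedge y').
\end{equation}
We call $p$ and $q$ the \emph{endpoints} of a generator $h_{S,T}$ with $S\cup T=(p,q]$. The intervals $(p,r]$ and $(q,s]$ \emph{cross} if $p<q<r<s$.

\begin{lemma}\label{lem:conseq}
The following hold in $A_n$.
\begin{enumerate}
\item $be_t\wedge\eta_{p,q}=0$ for $t\le q$, and $\iota_c\eta_{p,q}=0$ for $c>p$.
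\item $A_n$ is spanned by monomials in which the intervals of the factors $h_{S,T}$ do not cross.
\item $A_n$ is spanned by monomials in which no two factors $h_{S,T}$ share an endpoint.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (R1) with $k=1$ to $(p,q,q,q)$ and $(p,p,p,q)$.

For (2), a crossing product either vanishes by (R3) or is a sum of nested products by (R2). The replacement keeps the number of factors and increases the sum of the squared lengths of the intervals, so the process ends.

For (3), use (R1) for $(p,q,r,r)$ or $(p,p,r,s)$, or (R2) for $(p,q,q,s)$. In each case the number of factors $h_{S,T}$ drops.
\end{proof}

\section{The Cartan--Eilenberg spectral sequence}\label{sec:cess}

\subsection{Notation and preliminaries}
Let $\epsilon_1,\epsilon_2,\dots$ be the standard weights. Put $\epsilon_I=\sum_{i\in I}\epsilon_i$, $\varpi_r=\epsilon_{(0,r]}$ and $\alpha_i=\epsilon_i-\epsilon_{i+1}$. For a weight $\gamma$ write
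\[ \langle\gamma,\alpha_i\rangle=\gamma_i-\gamma_{i+1},\qquad \pr(\gamma)=\gamma_2+\gamma_4+\cdots\in\Z/2. \]
Give $R_{ac}$ \emph{weight} $\epsilon_a-\epsilon_c$ and \emph{size} $c-a$. The differential preserves both. The coefficient of $e_J$ in $\eta_{p,q}$ has weight $2\epsilon_J-\varpi_p-\varpi_q$, so $A_n$ is also graded by weight. A subscript $\nu$ denotes the part of weight $\nu$.

Let $G$ be a general linear group, $B$ its upper triangular subgroup, and $U\subset B$ the unitriangular group. Write $\Delta(\kappa)$ and $\nabla(\kappa)$ for the Weyl and dual Weyl modules of highest weight $\kappa$. A \emph{good filtration} is one whose quotients are dual Weyl modules. We use the following facts from \cite[II.4]{jantzen}.
\begin{enumerate}
\item[(G1)] $\Ext^*_G(\Delta(\kappa),M)=H^*(B,M\ot k_{-\kappa})$, where $k_{-\kappa}$ is the character of weight $-\kappa$. If $M$ has a good filtration, this is concentrated in degree $0$, where it equals the weight space $M^U_\kappa$. Its dimension is the multiplicity of $\nabla(\kappa)$ in $M$.
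\item[(G2)] Tensor products and restriction to Levi subgroups preserve the existence of good filtrations.
\item[(G3)] A good filtration can be reordered along any total order refining dominance, with the smallest weights at the bottom. Dual Weyl modules have no self-extensions.
\end{enumerate}

\subsection{Background: A non-normal quotient}
Take $\Gamma=\F_2[G]$ and $\Sigma=\F_2[U]$. The polynomial part of $\Gamma\,\square_\Sigma\,\F_2$ is the flag algebra
\[ \Phi=\bigoplus_\kappa\nabla(\kappa), \]
summed over partitions. It is generated by those minors of a generic matrix $(x_{ac})$ that use an initial set of rows, with $G$ acting on the columns. The following lemma is due to Grosshans \cite{grosshans}.

\begin{lemma}\label{lem:gross}
Let $G$ act on a commutative differential graded algebra $M$, which is a direct sum of finite-dimensional polynomial modules with good filtrations. Let $F_\kappa M$ be the largest submodule whose weights are all lexicographically at most $\kappa$. This is a multiplicative filtration by subcomplexes, and
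\[ \gr M\cong\bigoplus_\kappa M^U_\kappa\ot\nabla(\kappa)\subset M^U\ot\Phi \]
as differential graded algebras with $G$-action.
\end{lemma}

\begin{proof}
The filtration is multiplicative because weights add. By (G3), $\gr_\kappa M$ is a sum of copies of $\nabla(\kappa)$, and by (G1) its $\kappa$-weight space is $M^U_\kappa$. A $G$-map into a sum of copies of $\nabla(\kappa)$ is determined by its effect on $\kappa$-weight spaces. Hence the isomorphism respects differentials and products.
\end{proof}

\subsection{Adding one row}
Let $X^{(j)}$ be the quotient of $X_n$ by the $R_{ac}$ with $a>j$. Let $E_j$ have a basis indexed by $(j,n]$. The group $G_j=GL(E_j)$ acts on $X^{(j)}$ through the column indices $c>j$, and the action commutes with $d$. As a module, $X^{(j)}$ is a sum of tensor products of symmetric powers of $E_j$, so it has a good filtration. Put $Y_j=(X^{(j)})^{U_j}$. This algebra is graded by partitions, and $Y_0=\F_2$, $Y_n=X_n$.

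For a complex $M$ of $G_{j-1}$-modules, define a complex of $G_j$-modules
\[ \mathcal F(M)=M\ot\F_2[R_{jc}:c>j],\qquad d=d_M+\sum_{c>j}R_{jc}E_{jc}. \]
Here the $E_{jc}$ are matrix units in the Lie algebra of $G_{j-1}$; their actions commute and square to zero. Then $X^{(j)}=\mathcal F(X^{(j-1)})$. Let $\Phi$ be the flag algebra of $G_{j-1}$, placed in degree $0$, and put
\[ C=\mathcal F(\Phi)^{U_j},\qquad C_{\kappa,\kappa'}=\mathcal F(\nabla(\kappa))^{U_j}_{\kappa'}. \]

\begin{proposition}\label{prop:cess}
There is a multiplicative spectral sequence
\[ E_1=\bigoplus_\kappa H(Y_{j-1})_\kappa\ot H(C_{\kappa,\kappa'})\implies H(Y_j)_{\kappa'}. \]
\end{proposition}

\begin{proof}
By (G1) and (G2), the functor $\mathcal F(-)^{U_j}$ is exact on modules with good filtrations. Apply it to the filtration of Lemma \ref{lem:gross} on $X^{(j-1)}$. The filtration is finite in each size.
\end{proof}

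By (G1), the first factor in $E_1$ is $\Ext_\Sigma(\F_2,X^{(j-1)})_\kappa$. The second takes the place of the cohomology of the kernel in an ordinary Cartan--Eilenberg spectral sequence. We now compute it.

Let $e=n-j$. Number the columns of $(x_{ac})$ by $0,\dots,e$ and write $y_c=R_{j,j+c}$. Then $dx_{a0}=0$, and $dx_{ac}=x_{a0}y_c$ for $c\ge1$. Define elements of $C$ as follows:
\begin{itemize}
\item $w_r$ is the minor on rows $1,\dots,r$ and columns $1,\dots,r$, and $z_r=dw_r$;
\item $u_r$ is the minor on rows $1,\dots,r$ and columns $0,\dots,r-1$;
\item $v_r$ is obtained from $w_r$ by replacing the last row with $(y_1,\dots,y_r)$.
\end{itemize}
Here $1\le r\le e$, and $u_{e+1}$ is also allowed. The $u_r$ and $v_r$ are cycles. The bidegree $(\kappa,\kappa')$ is $(\varpi_r,\varpi_r)$ for $w_r$ and $z_r$, it is $(\varpi_r,\varpi_{r-1})$ for $u_r$, and it is $(\varpi_{r-1},\varpi_r)$ for $v_r$.

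\begin{lemma}\label{lem:local}
We have $H(C)=\F_2[u_r,v_r,w_r^2]/(u_rv_r)$. The group $H(C_{\kappa,\kappa'})$ is zero unless $(\kappa,\kappa')$ is admissible. In that case it is one-dimensional, in degree $\sum_r\max(\kappa'_r-\kappa_r,0)$.
\end{lemma}

\begin{proof}
Call a monomial in the $u,v,w,z$ \emph{standard} if it is divisible by no $u_rv_r$. We first show that the standard monomials are independent. Set $x_{ac}=0$ whenever $c\ge1$ and $a\ne c$. Then
\[ w_r=x_{11}\cdots x_{rr},\quad u_r=w_{r-1}x_{r0},\quad v_r=w_{r-1}y_r,\quad z_r=\sum_{i\le r}x_{i0}y_i\,w_r/x_{ii}. \]
In a lexicographic order beginning $x_{e+1,0}>\dots>x_{10}$, the leading term of $z_r$ is $w_{r-1}x_{r0}y_r$. The exponents of $x_{r0}$ and $y_r$ in the leading term of a standard monomial determine its exponents of $u_r,v_r,z_r$. The exponents of the $x_{ii}$ then determine those of the $w_r$. So the leading terms are distinct.

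In a standard monomial of bidegree $(\kappa,\kappa')$, the exponents of $u_r$ and $v_r$ are $\max(\kappa_r-\kappa'_r,0)$ and $\max(\kappa'_r-\kappa_r,0)$. The exponents of $w_r$ and $z_r$ add up to $t_r=t_r(\kappa,\kappa')$. Hence there are $\prod_r(t_r+1)$ such monomials if all $t_r\ge0$, and none otherwise. By (G1), the branching rule and Pieri's rule, $\dim C_{\kappa,\kappa'}$ counts the partitions $\mu$ with
\[ \max(\kappa_{r+1},\kappa'_{r+1})\le\mu_r\le\min(\kappa_r,\kappa'_r)\quad\text{for all }r. \]
This is the same number, so the standard monomials form a basis.

It follows that $C_{\kappa,\kappa'}$ is a fixed monomial in $u,v$ times the tensor product of the degree $t_r$ parts of the complexes $\F_2[w_r,z_r]$. The cohomology of $\F_2[w_r,z_r]$ is $\F_2[w_r^2]$. Finally, $u_rv_r$ is a boundary because its bidegree has $t_r=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis}]
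We show by induction that $H(Y_j)$ has a basis indexed by sequences $\emptyset=\kappa^0,\dots,\kappa^j$ with admissible consecutive pairs and with $\kappa^j$ having at most $n-j$ parts. Here $|\kappa^i|$ counts the factors $R_{ac}$ with $a\le i<c$, a grading which $d$ preserves. By induction and Lemma \ref{lem:local}, the $E_1$ page of Proposition \ref{prop:cess} has such a basis.

For an admissible pair, the evenness of $t_1,t_3,\dots$ gives
\[ \sum_r\min(\kappa_r,\kappa'_r)\equiv\pr(\kappa)+\pr(\kappa')\pmod 2. \]
The degree in Lemma \ref{lem:local} is $|\kappa'|-\sum_r\min(\kappa_r,\kappa_r')$. So a sequence has degree congruent to $\sum_{i\le j}|\kappa^i|+\pr(\kappa^j)$. Differentials preserve this quantity and raise degree by one, so they vanish. This completes the induction.

For $j=n$ we obtain a basis $\{a_\pi\}$ of $H_n$ indexed by patterns, in which degree and size agree modulo $2$. Weight $\nu$ has size $\sum_a(n-a)\nu_a$, and $\sum_a\nu_a=0$. Therefore
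\begin{equation}\label{eq:parity}
(H_n^d)_\nu=0\quad\text{unless}\quad d\equiv\pr(\nu).
\end{equation}

Order patterns by size, and then lexicographically starting from $\kappa^{n-1}$. The iterated filtration on $H_n$ is multiplicative. By Lemma \ref{lem:local}, the product $a_\pi a_\rho$ in $\gr H_n$ is $0$ if one of the hyperplanes $\kappa^{j-1}_r=\kappa^j_r$ strictly separates $\pi$ from $\rho$. Otherwise it is $a_{\pi+\rho}$. In particular, squaring doubles the leading pattern of a nonzero element. So $H_n$ is reduced.

The inequalities $t_r\ge0$ define a convex cone $\mathcal C$ with coordinates $\kappa^j_r$ for $r\le\min(j,n-j)$. Its dimension is $\delta=\lfloor n^2/4\rfloor$. The hyperplanes above cut $\mathcal C$ into closed cells of dimension $\delta$. On each cell the $t_r$ are linear, so the patterns in the cell are its points in a lattice of full rank.

Let $\mathcal C'$ be an intersection of $\mathcal C$ with some of these hyperplanes and their closed half-spaces. The patterns in $\mathcal C'$ span a quotient ring $Q(\mathcal C')$ of $\gr H_n$. We claim that it is Cohen--Macaulay of dimension $\dim\mathcal C'$. If no hyperplane cuts $\mathcal C'$, it is a normal affine semigroup ring, and the claim is Hochster's theorem \cite{hochster}. If a hyperplane cuts $\mathcal C'$ into $\mathcal C^+$ and $\mathcal C^-$, there is an exact sequence
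\[ 0\to Q(\mathcal C')\to Q(\mathcal C^+)\oplus Q(\mathcal C^-)\to Q(\mathcal C^+\cap\mathcal C^-)\to0. \]
The claim follows from the depth lemma, by induction on the number of cutting hyperplanes.

Thus $\gr H_n$ is Cohen--Macaulay of dimension $\delta$. Our filtration is an iterate of finitely many $\Z$-filtrations, each finite in every size, so the same holds for $H_n$.
\end{proof}

Write $\Frac$ for the total ring of fractions.

\begin{lemma}\label{lem:frob}
If $z\in\Frac H_n$ and $z^2\in H_n$, then $z\in H_n$.
\end{lemma}

\begin{proof}
We may assume $z\neq0$, and we induct on the leading pattern $\rho$ of $z^2$. If $\rho=2\pi$ for a pattern $\pi$, replace $z$ by $z+a_\pi$.

Suppose instead that $\rho$ is not twice a pattern, and choose a cell containing it. For a pattern $\pi$ in this cell, $(za_\pi)^2$ has leading pattern $\rho+2\pi$. This is again not twice a pattern, by the lattice description of the cell. Squares of elements of $H_n$ have doubled leading patterns, so the $za_\pi$ are linearly independent modulo $H_n$. The number of these $\pi$ of size at most $t$ grows like $t^\delta$. But the cyclic module $(H_n+H_nz)/H_n$ is killed by a nonzerodivisor, so it has dimension less than $\delta$. This is a contradiction.
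\end{proof}

\section{Equivariant functions}\label{sec:borel}

\subsection{Background: Square-zero matrices and the Frobenius kernel}
Let $Z_n$ be the variety of strictly upper triangular $n\times n$ matrices $N$ with $N^2=0$. If $L$ is a perfect field and $N\in Z_n(L)$, then evaluation at the entrywise square root of $N$ kills boundaries. It gives a homomorphism $H_n\to L$ sending $b$ to $N$. Every homomorphism arises in this way, because $b^2=0$ in $H_n$ and the square of any class is a polynomial in the $b_{ac}$.

Fix an algebraic closure $K$ of $\F_2$. Since $H_n$ is reduced, $H_n\ot K$ is an algebra of functions on $Z_n(K)$.

Now let $G=GL_n$ over $K$. A subscript $(1)$ denotes a Frobenius kernel, a superscript $(1)$ a Frobenius twist, and $\Bb=B/B_{(1)}$. By \cite{may} (see also \cite{priddy}), the natural map from the cobar complex of $K[U_{(1)}]$ to $X_n\ot K$ is a quasi-isomorphism. It is equivariant for conjugation by $B$. For $\gamma\in\Z^n$ put
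\[ \cH^d(\gamma)=H^d(B_{(1)},K_{-\gamma})=\bigoplus_{\nu\equiv\gamma\bmod2}(H_n^d)_\nu\ot K_{-\gamma}. \]
The torus acts on the summand indexed by $\nu$ through $-(\nu+\gamma)$. By \eqref{eq:parity}, $\cH^d(\gamma)=0$ unless $d\equiv\pr(\gamma)$.

\begin{definition}
For $g\in B$, let $\tilde g$ be its entrywise square. A function $\psi$ from $Z_n$ to a $G$-module $M$ has \emph{type $\gamma$} if
\[ \psi(\tilde gN\tilde g^{-1})=\gamma(g)^{-1}\,\tilde g\,\psi(N)\quad\text{for all }g\in B. \]
\end{definition}

The elements of $H_n\ot M$ of type $\gamma$ form the space $(\cH^*(\gamma)\ot M^{(1)})^B$.

\subsection{Induction to minimal parabolics}
Let $P_i\supset B$ be the minimal parabolic subgroup for $\alpha_i$. Write $\Ind_i$ for induction from $\Bb$ to $P_i/(P_i)_{(1)}$. Its derived functors vanish above degree $1$. The next lemma is a version of Demazure's argument \cite{demazure}.

\begin{lemma}\label{lem:sl2}
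Let $M$ be a $G$-module.
\begin{enumerate}
\item If $\langle\gamma,\alpha_i\rangle=-1$, then $H^*(B,K_{-\gamma}\ot M)=0$ and $R^*\Ind_i\cH^d(\gamma)=0$.
\item If $\langle\gamma,\alpha_i\rangle=-2$, then multiplication by a class of degree one induces isomorphisms
\begin{align*}
H^{q-1}(B,K_{-\gamma-\alpha_i}\ot M)&\cong H^q(B,K_{-\gamma}\ot M),\\
R^q\Ind_i\cH^{d-1}(\gamma+\alpha_i)&\cong R^q\Ind_i\cH^d(\gamma).
\end{align*}
\end{enumerate}
The assertions about $R^*\Ind_i$ imply the same assertions about $H^*(\Bb,-\ot M^{(1)})$.
\end{lemma}

\begin{proof}
Suppose that all derived inductions of a $B$-module $E$ to $P_i$ vanish. Then $H^*(B,E\ot M)=0$. Moreover, the spectral sequence with terms $R^q\Ind_iH^d(B_{(1)},E)$ converges to zero \cite[I.6.12]{jantzen}. It has only two columns, so all its terms vanish. This applies to $E=K_{-\gamma}$ in case (1) by \cite[II.5.2]{jantzen}.

In case (2), let $E$ be the two-dimensional $P_i$-module with weights $\epsilon_i,\epsilon_{i+1}$, tensored with $K_{-\gamma-\epsilon_i}$. Its derived inductions vanish by the tensor identity, and it is an extension
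\[ 0\to K_{-\gamma}\to E\to K_{-\gamma-\alpha_i}\to0. \]
The first isomorphism follows. For the second we may assume $d\equiv\pr(\gamma)$, as otherwise both sides vanish. Parity then breaks the long exact sequence into
\[ 0\to H^{d-1}(B_{(1)},E)\to\cH^{d-1}(\gamma+\alpha_i)\to\cH^d(\gamma)\to H^d(B_{(1)},E)\to0, \]
and $R^*\Ind_i$ kills the two ends. The last sentence follows from generalized Frobenius reciprocity and the tensor identity.
\end{proof}

\begin{lemma}\label{lem:straighten}
Let $\gamma$ be dominant and let $I\subset(0,n]$. Starting from $\gamma-2\epsilon_I$, a sequence of moves $\gamma'\mapsto\gamma'+\alpha_i$, each made when $\langle\gamma',\alpha_i\rangle=-2$, leads to a weight which is dominant or pairs to $-1$ with some simple root.
\end{lemma}

\begin{proof}
The pairing of $\gamma-2\epsilon_I$ with $\alpha_i$ is at least $-2$. Equality holds exactly when $\gamma_i=\gamma_{i+1}$, $i\in I$ and $i+1\notin I$. The pairs $\{i,i+1\}$ of this kind are disjoint, so we can make all the corresponding moves. The result is $\gamma$ minus a vector with entries $0,1,2$. A pairing below $-1$ would require $\gamma_i=\gamma_{i+1}$ and the entries $2,0$ in positions $i,i+1$, and all such pairs have been changed to $1,1$.
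\end{proof}

\begin{proposition}\label{prop:vanish}
If $\gamma$ is dominant and $\sigma$ is a partition with at most $n$ parts, then
\[ H^q(\Bb,\cH^d(\gamma)\ot\nabla(\sigma)^{(1)})=0\quad\text{for all }q>0. \]
\end{proposition}

\begin{proof}
Let $W$ range over tensor products of exterior powers of the standard representation. We first claim that, for dominant $\gamma$,
\begin{equation}\label{eq:even}
H^q(B,K_{-\gamma}\ot W^{(1)})=0\quad\text{unless}\quad q\equiv\pr(\gamma).
\end{equation}
This holds for $W=K$ by (G1). The module $K_{-\gamma}\ot(\Lambda^r)^{(1)}$ is filtered by the characters $K_{-(\gamma-2\epsilon_I)}$. Each move in Lemma \ref{lem:straighten} changes $\pr$ by one, and by Lemma \ref{lem:sl2} it shifts cohomology by one. So \eqref{eq:even} follows by induction on the number of factors.

Next we prove the proposition with $W$ in place of $\nabla(\sigma)$, for all $\gamma$ and $W$ at once. We induct on $d$, and for fixed $d$ on $q$. Consider the spectral sequence
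\begin{equation}\label{eq:lhs}
E_2^{q,d}=H^q(\Bb,\cH^d(\gamma)\ot W^{(1)})\implies H^{q+d}(B,K_{-\gamma}\ot W^{(1)}).
\end{equation}
No differential hits $E_2^{1,d}$, and by induction on $d$ none leaves it. If $\cH^d(\gamma)\ne0$, then $d+1\not\equiv\pr(\gamma)$. Hence $E_2^{1,d}=0$ by \eqref{eq:even}.

Let $q\ge2$. The highest weight line of $\Lambda^r$ gives an inclusion
\[ \cH^d(\gamma)\subset\cH^d(\gamma+2\varpi_r)\ot(\Lambda^r)^{(1)}. \]
Its cokernel is filtered by modules $\cH^d(\gamma+2\varpi_r-2\epsilon_I)$. After tensoring with $W^{(1)}$, these have no $H^{q-1}$, by Lemmas \ref{lem:sl2} and \ref{lem:straighten} and the inductive hypotheses. So the group $H^q$ for $(\gamma,W)$ injects into the one for $(\gamma+2\varpi_r,\Lambda^r\ot W)$. Repeating this, we may assume that every torus weight of the finite-dimensional module $\cH^d(\gamma)$ is antidominant. Then $H^q$ vanishes by (G1) and (G2).

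Finally, $\nabla(\sigma)$ is a quotient of $\bigotimes_a\Lambda^{\sigma^t_a}$, where $\sigma^t$ is the conjugate partition. The kernel is filtered by modules $\nabla(\sigma')$ with $\sigma'<\sigma$. Induction on $\sigma$ finishes the proof.
\end{proof}

Write $s_\sigma$ for a Schur function, $f[p_2]=f(x_1^2,x_2^2,\dots)$, and $\langle\,,\rangle$ for the Hall inner product.

\begin{corollary}\label{cor:count}
Let $\gamma$ and $\sigma$ be partitions with at most $n$ parts. The elements of $H_n\ot\nabla(\sigma)$ of type $\gamma$ form a space of dimension $|\langle s_\sigma[p_2],s_\gamma\rangle|$.
\end{corollary}

\begin{proof}
The analogue of \eqref{eq:lhs} for $\nabla(\sigma)$ collapses. It identifies this space with $\Ext_G^*(\Delta(\gamma),\nabla(\sigma)^{(1)})$. The space lies in degrees of one parity, so its dimension is the absolute value of the Euler characteristic. By (G1), that Euler characteristic is $\langle s_\sigma[p_2],s_\gamma\rangle$.
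\end{proof}

\section{The presented algebra vs.\ the May $E_2$ page}\label{sec:compare}

Write $A=A_n$. Theorem \ref{thm:main} follows from three statements:
\begin{enumerate}
\item the relations hold in $H_n$, so that there is a map $A\to H_n$;
\item this map is surjective;
\item $\dim A_\nu\le\dim(H_n)_\nu$ for every weight $\nu$.
\end{enumerate}
We prove (1) in Proposition \ref{prop:hold}, (2) in Proposition \ref{prop:onto}, and (3) in Proposition \ref{prop:bound}.

A \emph{matching} $\pi$ is a set of disjoint pairs $a=(i,j)$ with $i<j$, called \emph{arcs}. Given units $x_a$, put
\[ N_{\pi,x}=\sum_{a=(i,j)\in\pi}x_a^2E_{ij}. \]
Over a perfect field, every point of $Z_n$ is $U$-conjugate to a unique $N_{\pi,x}$ (Lemma \ref{lem:orbits}). An interval is \emph{closed} if it is a union of arcs.

\subsection{The map $A\to H_n$}
The minors $h_{S,T}$ are cycles. Indeed, expanding a bordered determinant gives
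\[ d\det R_{S,T}=\sum_{j\notin S\cup T}\det R_{S\cup j,\,T\cup j}, \]
and each term has a zero row or column when $S\cup T$ is an interval.

\begin{lemma}\label{lem:eta}
The vector $\eta_{p,q}\in H_n\ot\Lambda V$ has type $\varpi_p+\varpi_q$. Its value at $N_{\pi,x}$ is zero unless $(p,q]$ is closed. In that case the value is $(\prod x_a)\,e_{(0,p]\cup S}$, where the product is over the arcs in $(p,q]$ and $S$ is the set of their left ends.
\end{lemma}

\begin{proof}
The value at $N_{\pi,x}$ and the behaviour under the torus are immediate. For $U$, let $q-p=2k$ and restrict $N$ to the subquotient of $V$ with basis $(p,q]$. If it has rank less than $k$ there, then $\eta_{p,q}(N)=0$.

Otherwise its kernel and image coincide. So there is a unique $k$-vector $h$ with
\[ (\Lambda^kN)(y)=\frac{y\wedge h}{e_{(p,q]}}\,h\quad\text{for all }y. \]
The coefficient of $e_S$ in $h$ has square $\det N_{S,T}$, so $\eta_{p,q}(N)=e_{(0,p]}\wedge h$. This description is $U$-equivariant.
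\end{proof}

\begin{proposition}\label{prop:hold}
Relations \textup{(R1)--(R3)} hold in $H_n$.
\end{proposition}

\begin{proof}
Since $H_n$ is reduced, Lemma \ref{lem:eta} lets us check them at the points $N_{\pi,x}$. If $(p,r]$ and $(q,s]$ are closed, then so are $(p,q]$, $(q,r]$ and $(r,s]$. This proves (R3). It also shows that the right sides of (R1) and (R2) vanish unless these three intervals are closed.

For (R1) we may assume that $(p,q]$ and $(r,s]$ are closed. The indices that $\Omega_b^k$ can move with nonzero result are the right ends of the arcs contained in $(q,r]$. There are at most $(r-q)/2$ of these, with equality exactly when $(q,r]$ is closed. In that case moving them all gives $\eta_{q,s}\ot\eta_{p,r}$.

For (R2) we may assume that $(p,s]$ and $(q,r]$ are closed. The indices that $\Omega_1^k$ can move are the left ends lying in $(r,s]$, and their arcs lie in $(r,s]$. There are at most $(s-r)/2$ of these, with equality exactly when $(r,s]$ is closed. In that case moving them all gives $\eta_{p,r}\ot\eta_{q,s}$.
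\end{proof}

\begin{proposition}\label{prop:onto}
The map $A\to H_n$ is surjective.
\end{proposition}

\begin{proof}
Let $A'\subset H_n\ot K$ be the image of $A\ot K$. It is $B$-stable by Lemma \ref{lem:eta}. It contains $H^0_n$, and also $H_n^1$, which is spanned by the $R_{a,a+1}$. Suppose that $d$ is the least degree in which $Q=(H_n^d\ot K)/A'^d$ is nonzero. Choose a $B$-stable line in $Q$, of weight $\nu$ in the grading of Section \ref{sec:cess}. Define $A'(\gamma)\subset\cH^d(\gamma)$ and its quotient $Q(\gamma)$ in the evident way.

Let $\gamma$ be the unique sum of distinct $\varpi_g$, $1\le g\le n$, with $\gamma\equiv\nu\bmod2$. By Lemma \ref{lem:conseq}(3), $A'(\gamma)$ is spanned by monomials whose factors $h_{S,T}$ have distinct endpoints. Considering weights modulo $2$, the nonzero endpoints are exactly the $g$ occurring in $\gamma$. By Lemma \ref{lem:eta}, $A'(\gamma)$ is therefore a $B$-quotient of $M^{(1)}$ for a $G$-module $M$. Explicitly, $M$ is a sum of tensor products of $K[\mathfrak{gl}_n]$ with duals of exterior powers of $V$.

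Fix $i$ and put $\gamma'=\gamma-2\varpi_i$, so that $\langle\gamma',\alpha_i\rangle$ is $-1$ or $-2$. Consider the exact sequence
\[ \Ind_iA'(\gamma')\to\Ind_i\cH^d(\gamma')\to\Ind_iQ(\gamma')\to R^1\Ind_iA'(\gamma'). \]
The last term vanishes, because $A'(\gamma')$ is a quotient of $(M\ot K_{\varpi_i})^{(1)}$ and $R^2\Ind_i=0$. By Lemma \ref{lem:sl2}, the second term is either zero or the image of $\Ind_i\cH^{d-1}(\gamma'+\alpha_i)$ under multiplication by a class of degree one. In the latter case the multiplication lands in $A'(\gamma')$, by minimality of $d$. So the first map is onto, and $\Ind_iQ(\gamma')=0$.

Now $Q(\gamma')$ contains the character $K_{-(\nu+\gamma')}$, whose induction is nonzero if $\langle\nu+\gamma',\alpha_i\rangle\ge0$. This pairing is even, so it is at most $-2$. Hence $\langle\nu,\alpha_i\rangle\le0$ for every $i$. Every weight of $X_n$ has $\nu_1\ge0\ge\nu_n$, so $\nu=0$. This forces $d=0$, a contradiction.
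\end{proof}

\subsection{The function $\Theta$}
Fix $m=2l$ and integers $n\ge\gamma_1\ge\dots\ge\gamma_m\ge0$. Let $F$ have basis $f_1,\dots,f_m$. In this subsection $N$ is a point of $Z_m$, and $B$ and $U$ are subgroups of $GL(F)$. The matrix $b$ and the vectors $\eta_{p,q}$ have coefficients in $A$.

Call a matching of $(0,m]$ \emph{generic} if it has $l$ arcs and no crossings. Call $N$ generic if its matching is. For an arc $a=(i,j)$ put $\eta_a=\eta_{\gamma_j,\gamma_i}$. For a vector $\phi$ of $F$ define
\[ D_\phi:V\to V\ot F,\qquad D_\phi v=bv\ot\phi+v\ot N\phi, \]
and extend $D_\phi$ to exterior powers. Since $b^2=0$ and $N^2=0$, we have $D_{N\phi}=D_\phi b$. Writing $D_{\phi,\phi'}(y\ot y')=D_\phi y\wedge D_{\phi'}y'$, we obtain, for a scalar $c$,
\begin{equation}\label{eq:shear}
D_{\phi+c\phi',\phi'}=\sum_kc^kD_{\phi,\phi'}\Omega_1^k,\qquad
D_{\phi+cN\phi',\phi'}=\sum_kc^kD_{\phi,\phi'}\Omega_b^k.
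\end{equation}

\begin{definition}
Let $N=uN_{\pi,x}u^{-1}$ be a generic point over a perfect field $L$, with $u\in U(L)$. Put
\[ \Theta(N)=\bigwedge_{a=(i,j)\in\pi}x_a^{-\gamma_i}\,D_{uf_j}\eta_a\ \in\ A\ot\Lambda(V\ot F)\ot L. \]
\end{definition}

\begin{lemma}\label{lem:welldef}
The element $\Theta(N)$ does not depend on $u$, and $\Theta$ has type $\gamma$.
\end{lemma}

\begin{proof}
We may take $N=N_{\pi,x}$. Replacing $u=1$ by an element $z\in U$ commuting with $N$ applies $1\ot z$ to $\Theta(N)$. So it suffices to treat generators of this centralizer.

The $f_j$, for $j$ a right end, form a basis of $F$ over $L[N]/N^2$. The algebra of endomorphisms commuting with $N$ therefore has a basis of maps $E$ of the following form: for arcs $a=(i,j)$ and $a'=(i',j')$, the map $E$ sends $f_j$ to $f_{j'}$ or to $Nf_{j'}$, and kills the other $f$'s at right ends. These maps have disjoint matrix supports, and a product of two is zero or another such map. Hence the centralizer is generated by the elements $1+cE$ with $E$ strictly upper triangular. There are three cases.

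Suppose $Ef_j=f_{j'}$. Triangularity gives $i'<i$ and $j'<j$. As the arcs do not cross, $j'<i$, so $\gamma_{j'}\ge\gamma_i$. Every index occurring in $\eta_a$ then occurs in every term of $\eta_{a'}$. Thus $\Omega_1^k(\eta_a\ot\eta_{a'})=0$ for $k>0$, and \eqref{eq:shear} gives the invariance.

Suppose $Ef_j=Nf_{j'}$ with $a'\ne a$. Triangularity gives $i'<j$, so either $i'<i$ or $a'$ lies under $a$. If $i'<i$, then $\gamma_{i'}\ge\gamma_i$, and the first identity of Lemma \ref{lem:conseq}(1) gives $\Omega_b^k(\eta_a\ot\eta_{a'})=0$ for $k>0$. If $a'$ lies under $a$, then $\gamma_{j'}\ge\gamma_j$, and the same follows from \eqref{eq:dual} and the second identity.

Suppose $Ef_j=Nf_j$. We must show that $1+cb$ fixes $\eta_a$. The difference is a combination of terms $(\bigwedge_{t\in I}be_t)\wedge\partial_I\eta_a$, where $\emptyset\ne I\subset(0,\gamma_i]$ and $\partial_I$ is contraction with the $e_t^*$ for $t\in I$. For $t=\min I$, multiplication by $be_t$ commutes with $\partial_I$. It kills $\eta_a$ by Lemma \ref{lem:conseq}(1).

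Equivariance under $U$ is now built into the definition. A diagonal matrix $g$ replaces $x_a$ by $x_ag_i/g_j$. Since $\eta_a$ has exterior degree $(\gamma_i+\gamma_j)/2$, the factor for $a$ is transformed by $g_i^{-\gamma_i}g_j^{-\gamma_j}\tilde g$, as required.
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop:extend}
The function $\Theta$ is the restriction of an element of $A\ot\Lambda(V\ot F)\ot H_m$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:basis}, every component of $\operatorname{Spec}H_m$ has dimension $l^2$. By Lemma \ref{lem:orbits}, the generic point $N$ of a component is generic in our sense. Over its residue field we can write $N=uN_{\pi,x}u^{-1}$, with the entries of $u$ and the $x_a^2$ in that field. The interval spanned by an arc is closed. So Lemma \ref{lem:eta}, applied to $H_m$, shows that the product of the $x_a$ over that interval lies in the field. By induction from the innermost arcs, so does each $x_a$. Thus the finitely many coordinates of $\Theta$, with respect to a basis of $A\ot\Lambda(V\ot F)$, lie in $\Frac H_m$.

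We apply the criterion of Lemma \ref{lem:criterion}. Let $N\in Z_m(L[[t]])$ be as in that lemma, with reduction $N_0$. We must show that $\Theta(N)$ has no pole and that its residue depends only on $N_0$. Square roots are taken in the perfect closure of $L((t))$.

The orbit of $N_0$ has dimension at least $l^2-1$. After conjugating by an element of $B(L)$ chosen in terms of $N_0$, we may assume $N_0=N_{\pi,1}$. After a further conjugation by an element congruent to $1$, which does not affect the residue, $N$ has one of the forms in Lemma \ref{lem:slice}. Each arc split off in that lemma contributes a factor $D_{f_j}\eta_a$, which has no pole and whose residue is determined by $N_0$. This settles the case in which $\pi$ is generic. We examine the remaining factor in the other two cases.

\emph{Two unmatched points $i<j$.} Here $N=N_0+\lambda E_{ij}$ with $\lambda\ne0$. Identify $\Lambda V\ot\Lambda V$ with $\Lambda(V\ot f_i\oplus V\ot f_j)$. The remaining factor is
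\[ \sum_k\lambda^{\gamma_j/2-k}\,\Omega_b^k(\eta_{\gamma_j,\gamma_i}\ot\eta_{0,0}). \]
By (R1) for $(0,0,\gamma_j,\gamma_i)$, the terms with negative exponent vanish. The residue does not depend on $\lambda$.

\emph{One crossing $(i,j),(i',j')$, with $i<i'<j<j'$.} Put
\[ (s,r,q,p)=(\gamma_i,\gamma_{i'},\gamma_j,\gamma_{j'}). \]
Here $N=N_0+\lambda E_{i'j}+\mu(E_{ii'}+E_{jj'})$, and exactly one of $\lambda,\mu$ is nonzero.

If $\lambda\ne0$, then $N$ has the nested arcs $(i',j)$ and $(i,j')$, with $x^2=\lambda$ and $x^2=\lambda^{-1}$ respectively. We may take $uf_j=f_j$ and $uf_{j'}=f_{j'}+\lambda^{-1}f_j$. By \eqref{eq:shear}, the remaining factor is
\[ \sum_k\lambda^{(s-r)/2-k}\,D_{f_{j'},f_j}\,\Omega_1^k(\eta_{p,s}\ot\eta_{q,r}). \]

If $\mu\ne0$, then $N$ has the disjoint arcs $(i,i')$ and $(j,j')$, both with $x^2=\mu$. We may take $uf_{j'}=f_{j'}$ and $uf_{i'}=f_{i'}=\mu(f_j+\mu^{-1}Nf_{j'})$. The remaining factor is
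\[ \sum_k\mu^{(r-q)/2-k}\,D_{f_j,f_{j'}}\,\Omega_b^k(\eta_{r,s}\ot\eta_{p,q}). \]

By (R2) and (R1) respectively, neither expression has a pole, and both have residue
\[ D_{f_j}\eta_{q,s}\wedge D_{f_{j'}}\eta_{p,r}. \]
(When the exponents are not integers the residue is zero, and so is this product, by (R3) and our conventions.) The criterion now shows that the coordinates of $\Theta$ lie in $H_m$.

The resulting element agrees with $\Theta$ at every point $uN_{\pi,x}u^{-1}$ with $\pi$ generic. Indeed, both are regular functions of $x$ and of the square roots of the entries of $u$, and they agree at the generic value of these variables.
\end{proof}

\subsection{Counting}

\begin{proposition}\label{prop:bound}
For every weight $\nu$ we have $\dim A_\nu\le\dim(H_n)_\nu$.
\end{proposition}

\begin{proof}
Let $\gamma$ be as above, and let $n\ge\sigma_1\ge\dots\ge\sigma_l\ge0$. Put $\kappa=\gamma^t$ and $\tau=\sigma^t$, and suppose that $2\tau-\kappa=\nu$. The part of $\Lambda(V\ot F)$ of weight $\tau$ for $GL(V)$ is $\bigotimes_a\Lambda^{\tau_a}F$. Multiplication in the flag algebra of $GL(F)$ maps it onto $\nabla(\sigma)$. Applying this projection to $\Theta$ gives an element
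\[ \Psi\in A_\nu\ot H_m\ot\nabla(\sigma) \]
of type $\gamma$. Let $A(\gamma,\sigma)\subset A_\nu\ot K$ be the span of the coordinates of all values of $\Psi$ on $Z_m(K)$. By Corollary \ref{cor:count} for $GL(F)$,
\begin{equation}\label{eq:bound}
\dim A(\gamma,\sigma)\le|\langle s_\sigma[p_2],s_\gamma\rangle|.
\end{equation}

We next exhibit elements of $A(\gamma,\sigma)$. Let $\mathcal I$ be a multiset of $l$ pairwise noncrossing intervals $(p,q]$, where $p=q$ is allowed, and let $\gamma$ be the sorted list of their endpoints. Ties can be ordered so that $\mathcal I$ comes from a generic matching $\pi$. Let $\varepsilon_1,\dots,\varepsilon_l$ be the standard basis of $K^l$. A linear map $\phi:F\to K^l$ evaluates the flag algebra, and hence gives a functional on $\nabla(\sigma)$. Its value on $\Psi(N_{\pi,1})$ is the coefficient of
\[ \bigwedge_k\bigwedge_{c\le\sigma_k}(e_c\ot\varepsilon_k)\qquad\text{in}\qquad(1\ot\phi)\,\Theta(N_{\pi,1}). \]
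For $a=(i,j)$ we have $(1\ot\phi)D_{f_j}v=v\ot\phi f_i+bv\ot\phi f_j$, and the vectors $\phi f_i,\phi f_j$ are arbitrary.

We can restate this as follows. Place the $l$ vectors $\eta_{p,q}$, for $(p,q]\in\mathcal I$, in $l$ copies of $\Lambda V$. Apply a matrix $P+Qb$ to the copies, where $P,Q$ are scalar $l\times l$ matrices. Then take the coefficient of $e_{(0,\sigma_1]}\ot\dots\ot e_{(0,\sigma_l]}$. The result lies in $A(\gamma,\sigma)$, and we say that it is \emph{realized} by $(\mathcal I,\sigma)$. The order of the $\sigma_k$ does not matter, since we may permute the rows of $P$ and $Q$. Block diagonal matrices show that products are realized by unions of the data, provided the intervals still do not cross. The following elements are realized.
\begin{itemize}
\item The unit is realized by $\mathcal I=\{(g,g]\}$ and $\sigma=\{g\}$, for any $0\le g\le n$.
\item The generator $b_{ac}$ is realized by $\mathcal I=\{(c,c],(a-1,a-1]\}$ and $\sigma=\{c-1,a\}$. It is the coefficient of $e_{(0,c-1]}\ot e_{(0,a]}$ in $\Omega_b^1(e_{(0,c]}\ot e_{(0,a-1]})$.
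\item The coefficient of $e_J$ in $\eta_{p,q}$ is realized by
\[ \mathcal I=\{(p,q]\}\cup\{(c,c]:c\notin J\},\qquad\sigma=\{n\}\cup\{c-1:c\notin J\}, \]
where $c$ runs through $(0,n]$. Take $Q=0$, and let $P$ add every other copy of $V$ to the first. The copy containing $e_{(0,c]}$ must give up exactly $e_c$. So we obtain the coefficient of $e_{(0,n]}$ in $\eta_{p,q}\wedge\bigwedge_{c\notin J}e_c$.
\end{itemize}

Take finitely many monomials of weight $\nu$ with noncrossing intervals. Each is realized by some data. By adding copies of the data for the unit, we can make the multisets $\sigma$ the same for all of them, with every $g$ occurring as often as we like. The lists $\gamma$ then agree as well, because $\kappa=2\tau-\nu$ and $m=2l$. So these monomials lie in a single $A(\gamma,\sigma)$, and we may assume that all the differences $\tau_a-\tau_{a+1}$ for $a<n$ exceed the size of $\nu$. By Lemma \ref{lem:conseq}(2), it remains to bound the right side of \eqref{eq:bound} by $\dim(H_n)_\nu$.

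The standard involution $\omega$ on symmetric functions is an isometry which conjugates Schur functions and sends $p_k$ to $(-1)^{k-1}p_k$ \cite[I.2--I.4]{macdonald}. Hence $\omega(s_\sigma[p_2])=\pm s_\tau[p_2]$, and
\[ |\langle s_\sigma[p_2],s_\gamma\rangle|=|\langle s_\tau[p_2],s_\kappa\rangle|. \]
Both $\tau$ and $\kappa$ have at most $n$ parts, so we may compute in $n$ variables. Put $\rho=(n-1,\dots,0)$, and let $\chi_\mu$ be the Euler characteristic of $(X_n)_\mu$. Then
\[ \sum_\mu\chi_\mu x^{-\mu}=\prod_{a<c}(1+x_c/x_a)^{-1}. \]
By the bialternant formula, $\langle s_\tau[p_2],s_\kappa\rangle$ is the coefficient of $x^{\kappa+\rho}$ in
\[ \sum_{w\in S_n}\operatorname{sgn}(w)\,x^{2w(\tau+\rho)}\Big/\prod_{a<c}(x_a+x_c). \]
This coefficient is $\sum_w\operatorname{sgn}(w)\,\chi_{\nu-2(\tau+\rho-w(\tau+\rho))}$. For $w\ne1$ the subscript has negative size, by our choice of $\tau$. So the sum is $\chi_\nu$, and $|\chi_\nu|\le\dim(H_n)_\nu$.
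\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The spaces $(H_n)_\nu$ are finite-dimensional. So Propositions \ref{prop:hold}, \ref{prop:onto} and \ref{prop:bound} show that $A_n\to H_n$ is an isomorphism. The relations attached to $(p,q,r,s)$ do not depend on $n\ge s$. The presentation of the $E_2$ page follows by passing to the colimit.
\end{proof}

\appendix
\section{Square-zero matrices}

This appendix supplies the three lemmas used in Section \ref{sec:compare}.

\begin{lemma}\label{lem:orbits}
Over any field, each $N\in Z_m$ is $U$-conjugate to a unique matrix $\sum_{(i,j)\in\pi}c_{ij}E_{ij}$, where $\pi$ is a matching and all $c_{ij}\ne0$. For $m=2l$, its $B$-orbit has dimension at most $l^2$, with equality exactly when $\pi$ is generic. The dimension is $l^2-1$ exactly in the following two cases:
\begin{enumerate}
\item $\pi$ has $l-1$ arcs, no crossings, and no unmatched point under an arc;
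\item $\pi$ has $l$ arcs and one crossing.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the canonical form of a filtered complex \cite{barannikov}. The matching is determined by the ranks of the corner submatrices of $N$. If $Nu=uN'$ for two such matrices, comparing $(i,j)$ entries gives $c_{ij}=c'_{ij}$.

Melnikov \cite{melnikov} shows that the orbit has dimension $k(m-k)-c-f$. Here $k$ is the number of arcs, $c$ the number of crossings, and $f$ the number of pairs consisting of an arc and an unmatched point under it. The formula does not depend on the field, because the stabilizer of $\sum E_{ij}$ is cut out of $B$ by equations which set a matrix entry equal to zero or to another entry. The remaining assertions follow from it.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $O=L[[t]]$, with maximal ideal $\mathfrak m$. Suppose that $N\in Z_m(O)$ reduces to $N_0=N_{\pi,1}$, where $\pi$ is generic or of one of the two kinds above. Then $N$ is conjugate, by an element of $B(O)$ congruent to $1$, to a matrix of the following form, with $\lambda,\mu\in\mathfrak m$:
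\begin{itemize}
\item $N_0$, if $\pi$ is generic;
\item $N_0+\lambda E_{ij}$, if $i<j$ are the unmatched points;
\item $N_0+\lambda E_{i'j}+\mu(E_{ii'}+E_{jj'})$ with $\lambda\mu=0$, if $(i,j)$ and $(i',j')$ cross and $i<i'$.
\end{itemize}
\end{lemma}

\begin{proof}
View $(O^m,N)$ as a complex filtered by the spans $F_{\le j}$ of $f_1,\dots,f_j$. Let $(i,j)$ be an arc which crosses no other arc. The subquotient $F_{<j}/F_{\le i}$ is acyclic modulo $\mathfrak m$, and hence contractible. The image of $Nf_j$ in it is a cycle divisible by $t$. So we can alter $f_j$ by an element of $\mathfrak mF_{<j}$ to obtain a vector $\phi$ with $N\phi\in F_{\le i}$. Dually, we can find a covector $\psi\equiv f_i^*$ vanishing on $F_{<i}$ such that $\psi N$ vanishes on $F_{<j}$.

The operator
\[ v\mapsto\psi(Nv)\,\phi+\psi(v)\,N\phi \]
is a filtered chain map onto the span of $\phi$ and $N\phi$. On that span it is congruent to the identity, hence invertible. So the span splits off as a filtered summand. Project the other basis vectors onto the complement. Together with $N\phi$ and $\phi$, they form a basis related to the old one by an element of $B(O)$ congruent to $1$.

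After splitting off all such arcs, we are left with a complex of rank $0$, $2$ or $4$. The first two cases have the stated form. In rank $4$, clear the $(i,j')$ entry by adding to $f_{j'}$ a multiple of $f_j$ with coefficient in $\mathfrak m$. Then rescale so that the $(i,j)$ and $(i',j')$ entries are $1$. The equation $N^2=0$ says that the $(i,i')$ and $(j,j')$ entries agree, and that their product with the $(i',j)$ entry is zero.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $z\in\Frac H_m$. Consider homomorphisms $H_m\to L[[t]]$, with $L$ algebraically closed, whose kernel is a minimal prime and whose reduction $H_m\to L$ has kernel of height one. Suppose that for each of these the image of $z$ lies in $L[[t]]$, with constant term depending only on the reduction. Then $z\in H_m$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ have height one and put $O=(H_m)_{\mathfrak p}$. The local rings of the normalization of $O$ at its maximal ideals are discrete valuation rings. Each embeds in $L[[t]]$, compatibly with any given embedding of its residue field in $L$. The hypothesis therefore shows that $z$ is integral over $O$. It also shows that $O[z]$ has a single geometric point above each geometric point at $\mathfrak p$.

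So $O[z]$ is local, and its residue field is purely inseparable over that of $O$. Some power $z^{2^e}$ is then the sum of an element of $O$ and an element of the maximal ideal of $O[z]$. Since $O[z]/O$ has finite length, a power of that ideal lies in $O$. Increasing $e$, we get $z^{2^e}\in O$.

There are only finitely many $\mathfrak p$ of height one with $z\notin(H_m)_{\mathfrak p}$, so one $e$ works for all of them. As $H_m$ is Cohen--Macaulay, $z^{2^e}\in H_m$. Lemma \ref{lem:frob}, applied $e$ times, gives $z\in H_m$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{barannikov} S. A. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994), 93--115.
\bibitem{belmont} E. Belmont, \emph{A Cartan--Eilenberg spectral sequence for a non-normal extension}, arXiv preprint, 2018.
\bibitem{dm} D. M. Davis and M. Mahowald, \emph{Ext over the subalgebra $A_2$ of the Steenrod algebra for stunted projective spaces}, in Current Trends in Algebraic Topology, CMS Conf. Proc. 2, Amer. Math. Soc., 1982.
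\bibitem{demazure} M. Demazure, \emph{A very simple proof of Bott's theorem}, Invent. Math. 33 (1976), 271--272.
\bibitem{grosshans} F. D. Grosshans, \emph{Contractions of the actions of reductive algebraic groups in arbitrary characteristic}, Invent. Math. 107 (1992), 127--133.
\bibitem{hochster} M. Hochster, \emph{Rings of invariants of tori, Cohen--Macaulay rings generated by monomials, and polytopes}, Ann. of Math. 96 (1972), 318--337.
\bibitem{jantzen} J. C. Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{lin} W. Lin, \emph{On the May spectral sequence at the prime 2}, arXiv:2010.14754.
\bibitem{macdonald} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford Univ. Press, 1995.
\bibitem{may-thesis} J. P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras; application to the Steenrod algebra}, Ph.D. thesis, Princeton University, 1964.
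\bibitem{may} J. P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras}, J. Algebra 3 (1966), 123--146.
\bibitem{melnikov} A. Melnikov, \emph{$B$-orbits of nilpotent order 2 and link patterns}, Indag. Math. 24 (2013).
\bibitem{polo} P. Polo, \emph{Vari\'et\'es de Schubert et excellentes filtrations}, Ast\'erisque 173--174 (1989), 281--311.
\bibitem{priddy} S. B. Priddy, \emph{Koszul resolutions}, Trans. Amer. Math. Soc. 152 (1970), 39--60.
\bibitem{tangora} M. C. Tangora, \emph{On the cohomology of the Steenrod algebra}, Math. Z. 116 (1970), 18--64.
\end{thebibliography}

\end{document}
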